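\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}\numberwithin{equation}{section}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sg}{\mathfrak S}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Ranks of quadratic twists over function fields]{Ranks of quadratic twists determine elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

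\begin{abstract}
Let $q$ be prime to $6$ and larger than an absolute constant. We prove that a non-isotrivial elliptic curve over $\Fq(t)$ is determined up to isogeny by the ranks of its quadratic twists. We also show that, when root numbers allow, many twists give analytic rank exactly $2$ to one curve and prescribed ranks $0$ or $1$ to others. Both results follow from an asymptotic formula for mixed moments of twists by the values of a binary quartic form, with $q$ fixed and the degree tending to infinity.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Random Matrix Theory gives detailed predictions for the moments of central $L$--values in families \cite{KS,CFKRS}. For the quadratic twists of elliptic curves these moments carry information about ranks. Bui, Florea, Keating and Roditty-Gershon \cite{BFKR} computed the first two moments over $\Fq(t)$, together with mixed moments of two curves involving derivatives. They deduced that, barring root number obstructions, each of the pairs of analytic ranks $(0,1)$ and $(1,1)$ occurs for $\gg X/(\log X)^{6+\varepsilon}$ twists of norm up to $X$.

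Much has happened since. Li \cite{Li} evaluated the second moment over $\mathbb Q$ unconditionally. All moments of quadratic Dirichlet $L$--functions over $\Fq(t)$, for $q$ large in terms of the moment, were obtained in \cite{BDPW,MPPRW}. Goldfeld's conjecture over $\mathbb Q$ has been announced in \cite{OAI}, building on the work of Smith \cite{Smith} (see also \cite{BT}), and density-one non-vanishing over function fields is the subject of \cite{KPS}.

These results describe typical twists, whose rank is dictated by the root number. If two curves have the same root number in every twist, then their ranks can differ only where one of them is at least $2$. Conjecturally there are just $X^{3/4+o(1)}$ such twists \cite{CKRS}, so density theorems for the full family do not see them.

Zarhin and Parshin \cite{ZP} asked whether the ranks of an abelian variety over all finite extensions determine its isogeny class. For elliptic curves one can ask whether quadratic extensions already suffice. Kisilevsky \cite{Kis} used root numbers to recover the conductor of a semistable curve over $\mathbb Q$. Mazur and Rubin \cite{MR} found, for several $n$, non-isogenous curves whose $n$-Selmer groups agree in every quadratic twist.

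In this paper we answer the quadratic form of the question over $\Fq(t)$ for large $q$. We do so by computing moments inside the thin family of Gouv\^ea and Mazur \cite{GM}, in which the twists of one curve are forced to have a rational point.

We need some notation. Let $(q,6)=1$ and $K=\Fq(t)$. Let $E:y^2=x^3+ax+b$ be any elliptic curve over $K$, where $a,b\in\Fq[t]$, and choose $c$ with $\deg a\le4c$ and $\deg b\le6c$. Put
\[
F(u,v)=v(u^3+auv^2+bv^3).
\]
For $D=F(u,v)$, the twist $E\otimes\chi_D:Dy^2=x^3+ax+b$ has the point $(u/v,1/v^2)$.

Let $E_1,\dots,E_k$ be non-isotrivial elliptic curves over $K$, no two of which are isogenous over $\overline{\mathbb F}_q(t)$. One of them may be $E$. Fix equations $y^2=x^3+a_jx+b_j$ for them over $\Fq[t]$. Let $S$ be a finite set of places containing $0$, $\infty$ and the zeros of all $k+1$ discriminants. Let $\mathcal H_h$ be the set of pairs of polynomials $(u,v)$ with $\deg u\le h+2c$ and $\deg v\le h$ for which $D=F(u,v)$ is square-free of degree $2d=4h+6c$ and is a square in $K_P$ for every $P\in S$.

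With the centre at $s=1/2$, write $L(E_j\otimes\chi_D,s)=\LL(E_j\otimes\chi_D,T)$, where $T=q^{1/2-s}$. On $\mathcal H_h$ this is a polynomial of constant degree $N_j=8h+O(1)$, and
\begin{equation}\label{fe}
\LL(E_j\otimes\chi_D,T)=\epsilon_jT^{N_j}\LL(E_j\otimes\chi_D,1/T).
\end{equation}
Here $\epsilon_j$ is the root number of $E_j$. Indeed, twisting multiplies each local root number by $\chi_{D,P}(-1)$, and these signs have product $1$.

Define $\mathcal A(T_1,\dots,T_k)=\prod_P\mathcal A_P$ as follows. For $P\in S$, let $\mathcal A_P$ be the product of the Euler factors of the $\LL(E_j,T_j)$. For $P\notin S$, let $\mathcal A_P$ be the mean of
\[
\prod_{j=1}^k\bigg(1-\frac{\lambda_j(P)\chi\,T_j^{\deg P}}{|P|^{1/2}}+\frac{\chi^2\,T_j^{2\deg P}}{|P|}\bigg)^{-1},\qquad \chi=\Big(\frac{F(u,v)}P\Big),
\]
over the classes $(u,v)$ modulo $P^2$ with $P^2\nmid F(u,v)$. The $\lambda_j(P)$ are the normalized Frobenius traces of $E_j$. Finally, put $\nu_j=1$ if $E_j$ is isogenous to $E$ over $K$, and $\nu_j=0$ otherwise.

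\begin{theorem}\label{moment}
For every $k$ there are $q_0(k)$ and $\delta=\delta(k)>0$, independent of the curves, such that the following holds for $q\ge q_0(k)$. The function $\mathcal A$ continues holomorphically to $|T_j|\le q^{1/8}$. Near $(1,\dots,1)$ it is $\prod_j(1-T_j)^{\nu_j}$ times a non-vanishing function. As $h\to\infty$, uniformly for $1/2\le|T_j|\le2$,
\[
\frac1{|\mathcal H_h|}\sum_{(u,v)\in\mathcal H_h}\prod_{j=1}^k\LL(E_j\otimes\chi_{F(u,v)},T_j)
=\sum_{J\subset\{1,\dots,k\}}\mathcal A(T^J)\prod_{j\in J}\epsilon_jT_j^{N_j}+O(q^{-\delta h}),
\]
where $T^J$ is obtained from $(T_1,\dots,T_k)$ by inverting the $T_j$ with $j\in J$.
\end{theorem}

This is the shape predicted by the recipe of \cite{CFKRS}. The zero of $\mathcal A$ caused by a forced point appears in Young's conjectures for a different family \cite{Young}. Our main interest is in the consequences for ranks. Write $r_{E\otimes\chi_D}$ for the analytic rank, and let $D$ run over square-free polynomials.

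\begin{theorem}\label{pattern}
Let $q\ge q_0(k)$, $r_1=2$ and $r_2,\dots,r_k\in\{0,1\}$. Suppose that some quadratic twist gives $E_j$ the root number $(-1)^{r_j}$ for every $j$. Then, as $X\to\infty$,
\[
\#\big\{|D|\le X: r_{E_j\otimes\chi_D}=r_j\text{ for }1\le j\le k\big\}\gg_\varepsilon X^{1/2-\varepsilon}.
\]
\end{theorem}

\begin{theorem}\label{determine}
Let $q\ge q_0(1)$. Let $E$ and $E_1$ be non-isogenous elliptic curves over $K$, with $E_1$ non-isotrivial. Then for $\gg_\varepsilon X^{1/2-\varepsilon}$ square-free $D$ with $|D|\le X$ we have
\[
\rank(E\otimes\chi_D)(K)\ge1\qquad\text{and}\qquad \rank(E_1\otimes\chi_D)(K)=r_{E_1\otimes\chi_D}=0.
\]
In particular, a non-isotrivial elliptic curve over $K$ is determined up to isogeny by the Mordell--Weil ranks of its quadratic twists, and also by their analytic ranks.
\end{theorem}

\begin{corollary}\label{allq}
There is an absolute constant $B$ such that, for every $q$ prime to $6$, a non-isotrivial elliptic curve over $\Fq(t)$ is determined up to isogeny by its ranks over the extensions of degree at most $B$.
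\end{corollary}

The essential point is that $q_0$ does not depend on the curves. Equidistribution in the manner of Katz \cite{Katz} requires a constant field that is large in terms of the conductors, and so cannot treat all curves over one field. As far as we know, Theorems \ref{pattern} and \ref{determine} were not known over any $\Fq(t)$.

The results have limits. We have not computed $q_0$, and for small $q$ we obtain only Corollary \ref{allq}. The exponent $1/2$ is that of the family $\mathcal H_h$, and falls short of the expected $3/4$. The rank $2$ in Theorem \ref{pattern} is analytic, as only one point is exhibited. The method says nothing over number fields.

\section{Some useful lemmas}

Implied constants may depend on $q$, $S$ and the curves unless subscripts indicate otherwise. We write $A$ for a constant depending only on $k$, which may change from line to line. Throughout, $h$ is large in terms of all fixed data.

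Until the end of Section \ref{betti} we work over $\overline{\mathbb F}_q$, with coefficients in $\overline{\mathbb Q}_2\simeq\mathbb C$. All objects are defined over some finite field, which gives a meaning to weights. Let $\V_j$ be the rank two sheaf of $E_j$ on $\PP^1\setminus S$, twisted to have weight $0$, and put $\V=\bigoplus\V_j$. The $\V_j$ are symplectic and geometrically irreducible. By the isogeny theorem \cite{Zar} they are pairwise geometrically non-isomorphic. We extend $\V$ to $\PP^1$ by direct image, and we extend the Kummer sheaf $\chi_D$ by zero at the zeros of $D$.

Call $D\in H^0(\PP^1,\mathcal O(2d))$ \emph{good} if its zeros are simple and lie outside $S$. On the good locus,
\[
H=H_D=\bigoplus_jH_j,\qquad H_j=H^1(\PP^1,\V_j\otimes\chi_D)(\tfrac12),
\]
is an orthogonal local system of weight $0$, and $\LL(E_j\otimes\chi_D,T)=\det(1-T\,\mathrm{Frob}\,|\,H_j)$. Let $\mathcal N$ be the direct image of the constant sheaf from the cover that extracts a square root of $D$ at each point of $S$. Put
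\[
\W={\textstyle\bigwedge}H\otimes\mathcal N .
\]
We say that the summand $\bigotimes_j\bigwedge^{l_j}H_j$ has \emph{charge} $\kappa=(l_j-\frac12\dim H_j)_j$. The same definition applies to any space graded by $j$, and charges add under tensor products.

Let $Z$ be the affine space of pairs $w=(u,v)\in H^0(\mathcal O(h+2c)\oplus\mathcal O(h))$, and let $U\subset Z$ be the locus where $F(w)$ is good. A complex $\mathcal K$ on a smooth variety $V$ will be called \emph{deep} if $\mathcal K[\dim V]\in{}^pD^{\ge0}$.

\begin{lemma}\label{deep}
\begin{enumerate}
\item Lisse sheaves are deep. Deep complexes are preserved by derived direct image under open immersions, and by pullback along any morphism of smooth varieties.
\item If $\mathcal K$ is deep, then $H^i(V,\mathcal K)$ is unchanged by removing a closed subset of codimension at least $i+2$.
\item If $\Gm$ acts on an affine space $V$ with positive weights and $\mathcal K$ is equivariant, then $R\Gamma(V,\mathcal K)$ is the stalk of $\mathcal K$ at $0$.
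\end{enumerate}
\end{lemma}
\begin{proof}
Direct image under an open immersion is left $t$-exact. A morphism of smooth varieties is locally a composite of a smooth map and inclusions $i$ of smooth divisors, and $i^*[-1]$ is left $t$-exact by \cite[4.1.10]{BBD}. This proves (1). The local cohomology of a deep complex vanishes below the codimension of the support, which gives (2). Part (3) is the contraction principle \cite{Spr}.
\end{proof}

The \emph{bad part} of a non-zero $D$ is what remains of its divisor after the simple zeros outside $S$ are deleted.

\begin{lemma}\label{codim}
For $2\le\tau\le h$, let $Z_\tau\subset Z$ be the closed set where $F(w)$ is zero or has bad part of degree at least $\tau$. Then $Z_\tau$ has codimension at least $(\tau-1)/8$.
\end{lemma}
\begin{proof}
On $Z_\tau$, the section $F(w)$ vanishes on a divisor $G=\sum\mu_zz$ of degree $\tau-1$ or $\tau$ whose points outside $S$ have multiplicity at least $2$. For fixed $G$, restriction of $w$ to $G$ is a surjective linear map. Near $z$ we have $F=v\prod_{i=1}^3(u-\theta_iv)$ with the $\theta_i$ integral over the local ring. One factor must vanish to order at least $\mu_z/4$, and this has codimension at least $\mu_z/4$.

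If $z\notin S$, the four linear forms are pairwise independent at $z$. Then either $w(z)=0$ or one form vanishes doubly, so the codimension is also at least $2$. Letting $z$ move leaves codimension at least $\max(2,\mu_z/4)-1\ge\mu_z/8$.
\end{proof}

We next describe $H$ near a section $D_*\ne0$. Let $\Delta$ be the strict localization of $H^0(\mathcal O(2d))$ at $D_*$, and let $\Delta^\circ$ be its good locus. Near a zero $z$ of $D_*$, the section $D$ is a unit times a Weierstrass polynomial $W_z$. The coefficients of the $W_z$, with one scaling parameter, are coordinates on $\Delta$. Let $B_z$ be the dual of the vanishing cycles of $\V\otimes\chi_D$ at $z$, twisted like $H$. We use the following standard facts; see \cite[XIII, XV]{SGA7}, and \cite{Org} for bases of higher dimension.
\begin{enumerate}
\item[(V1)] $B_z$ is a local system on $\Delta^\circ$ with a symmetric form. It depends only on $W_z$ and on the line $\chi_{D/W_z}(z)$. For $z\notin S$,
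\[
B_z=\V_z\otimes\chi_{D/W_z}(z)\otimes H^1_c(\mathbb A^1,\chi_{W_z})(\tfrac12).
\]
If $\deg W_z$ is even, the radical of the last factor is a geometrically constant line of weight $-1$.
\item[(V2)] There are isometric maps $\iota_z:B_z\to H$ with mutually orthogonal images. Their sum is injective, because $H^2(\PP^1,\V\otimes\chi_{D_*})=0$.
\item[(V3)] Each component of $\Delta\setminus\Delta^\circ$ is cut out by a condition on one $W_z$. An element $g$ of its inertia group acts on $H$ as $1+\iota_z\,\mathrm{var}(g)\,\iota_z^*$, where the variation $\mathrm{var}(g):B_z^\vee\to B_z$ depends only on the data in (V1).
\end{enumerate}
By purity of the branch locus, these inertia groups generate $\pi_1(\Delta^\circ)$.

For $W$ monic and square-free of even degree with $W(0)\ne0$, let $\BB_W$ be the $H^1(\frac12)$ of the curve $y^2=tW(t)$. It is symplectic of dimension $\deg W$.

\begin{lemma}\label{split}
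\begin{enumerate}
\item On $\Delta^\circ$, the system $H$ is pulled back from the coordinates $W_z$ with $z$ in the bad part of $D_*$.
\item Let $I$ be a set of zeros of $D_*$ of even order outside $S$. Put $D'=D/\prod_{z\in I}W_z$ and $B_I=\bigoplus_{z\in I}B_z$, and let $R$ be the radical of $B_I$. There is a natural identification $B_I^\perp/R=H_{D'}$. There is also an orthogonal decomposition of local systems, graded by $j$,
\begin{equation}\label{dec}
H_D\simeq H_{D'}\oplus\bigoplus_{z\in I}\V_z\otimes\chi_{tD/W_z}(z)\otimes\BB_{W_z},
\end{equation}
which is compatible with this identification and with all the maps $\iota_z$. Two such decompositions differ by the exponential of a sum of skew endomorphisms $r\wedge\xi$, where $r\in R$ and $\xi$ is an invariant vector of $R\oplus H_{D'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If two local systems satisfy (V3) with the same local data, then any isometry of their stalks that respects the $\iota_z$ commutes with $\pi_1(\Delta^\circ)$. For (1), apply this to $H$ and the pullback of its restriction to a slice.

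For (2), note that $B_I^\perp$ is unramified along the discriminants of the $W_z$ with $z\in I$. Where each of these $W_z$ has a single root, $B_I^\perp$ is the $H^1_c(\frac12)$ of $\V\otimes\chi_{D'}$ on the complement of those roots. Its quotient by its radical is then $H_{D'}$, and this identification extends by the first paragraph.

At one stalk, choose a graded section $H_{D'}\to B_I^\perp$ respecting the $\iota_z$ for $z\notin I$, as (V2) allows. Its orthogonal complement is a minimal non-degenerate space containing $B_I$, and so is the second summand of \eqref{dec}. Witt's theorem identifies the two, and the first paragraph gives \eqref{dec}. Finally, an isometry that is trivial on $B_I$ and on $B_I^\perp/R$ is unipotent, with logarithm in $R\wedge B_I^\perp$.
\end{proof}

The same proof gives $\BB_{W_1W_2}\simeq\BB_{W_1}\oplus\BB_{W_2}$ near even powers of two distinct linear polynomials.

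Let $\J$ be the scheme of pairs $(D,w)$, where $D\ne0$ and $w$ is a section of $\mathcal O(h+2c)\oplus\mathcal O(h)$ modulo $D^2$ such that $F(w)$ is a unit times $D$. Let $\mathcal K$ be the derived direct image of $\W$ from the good locus of $\J$. Put $Z'=\{w\in Z:F(w)\ne0\}$, and let $\varphi:Z'\to\J$ send $w$ to $(F(w),w)$.

\begin{lemma}\label{jets}
The scheme $\J$ is smooth. \'Etale locally it is $\Gm\times\prod_z\J_z$, where $\J_z$ parametrizes the pairs $(W_z,w\bmod W_z^2)$. Outside $Z_{\lfloor h/2\rfloor}$, the complex $\varphi^*\mathcal K$ is the derived direct image of $\W$ from $U$.
\end{lemma}
\begin{proof}
The product decomposition is the Chinese remainder theorem. Lift a point of $\J_z$ to a pair of formal power series. Deformations of this pair are unobstructed, and by Weierstrass preparation they map onto the deformations of the point. Two of them have the same image exactly when they agree modulo $W_z^2$. Hence $\J_z$ is smooth, with tangent space $(\mathcal O_z/W_z^2)^2$.

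Outside $Z_{\lfloor h/2\rfloor}$, twice the bad part has degree at most $h$. So $Z'$ is smooth there over the product of the $\J_z$ with $z$ in the bad part. By Lemma \ref{split}(1), the sheaf $\W$ is locally pulled back from this product, and the last claim follows from smooth base change.
\end{proof}

\subsection{Outline of the proof}
Dirichlet coefficients near either end of the $L$--functions are averaged by a sieve. For all other coefficients we prove that the cohomology of $U$ vanishes in a range linear in $h$. This gives a power saving for large $q$, as in \cite{EVW,BDPW,MPPRW}.

Our $U$ is not a configuration space, and we do not use homological stability. Instead, Lemma \ref{deep} lets us compute on the degenerate pairs $w=f^{e/4}w_0$, with $e$ large and fixed. There $H$ breaks into blocks, one for each root of $f$. Collisions of two roots impose quadratic relations, and a Casimir computation shows that these force the charges to be nearly extreme. The use of Howe duality follows \cite{BDPW}, and the Casimir argument is modelled on Kostant's quadrics for a highest weight orbit. The Koszul complex on configuration spaces is of the kind in \cite{Knu}, and treating larger collisions as errors is in the spirit of \cite{GKRW}.

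\section{Main proposition}

\begin{proposition}\label{main}
For every $\eta>0$ there is $\delta_1>0$, depending only on $k$ and $\eta$, with the following property. If $h$ is large and $i\le\delta_1h$, then every charge $\kappa$ occurring in $H^i(U,\W)$ satisfies $|\kappa_j|\ge(4-\eta)h$ for all $j$.
\end{proposition}

\subsection{Reduction to a product of lines}
Let $e$ be a large multiple of $4$, to be chosen in terms of $k$ and $\eta$. Write $h=em/4+h_0$ with $0\le h_0<e/4$. Fix a pair $w_0$ for the parameter $h_0$ such that $D_0=F(w_0)\ne0$. The map $f\mapsto f^{e/4}w_0$ sends $Y=H^0(\mathcal O(m))$ to $Z$, and it sends $Y\setminus0$ to $Z'$.

Let $\mathcal K_Z$ be the derived direct image of $\varphi^*\mathcal K$ on $Z$. It is deep. It is also equivariant for scaling, which multiplies $D$ by a fourth power. Lemmas \ref{deep}, \ref{codim} and \ref{jets} therefore give, for $i<\min(h/20,m)$,
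\[
H^i(U,\W)=H^i(Z,\mathcal K_Z)=\mathscr H^i(\mathcal K_Z)_0=H^i(Y,\mathcal K_Z)=H^i(Y\setminus0,\mathcal K_Z).
\]
On $Y\setminus0$ the complex descends to $\PP^m=(\PP^1)^m/\Sg_m$. Let $\mathcal K_m$ be its pullback to $(\PP^1)^m$. This is a deep complex, defined for every $m\ge0$, and its charges satisfy $|\kappa_j|\le em+O(1)$. By the Gysin sequence, it is enough to bound the charges in
\begin{equation}\label{goal}
H^i\big((\PP^1)^m,\mathcal K_m\big)^{\Sg_m},\qquad i\le\delta_1h.
\end{equation}

\subsection{The local structure of $\mathcal K_m$}
Let $C_0\subset\PP^1$ be the complement of $S$ and of the zeros of $D_0$, and put $\V'=\V\otimes\chi_{tD_0}$. For $r=1,2$, consider the triples $(z,W,w)$ with $z\in C_0$, with $W$ monic of degree $re$ and prime to $S$, and with $w$ a pair modulo $W^2$ such that $F(w)$ is a unit times $W$. On this space take the derived direct image of $\bigwedge(\V'_z\otimes\BB_W)$ from the locus where $W$ is square-free. Let $\mathcal M_r$ be its pullback to $C_0^r$ under
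\[
(z_1,\dots,z_r)\longmapsto(z_1,f^e,f^{e/4}w_0),\qquad f=\prod_\alpha(t-z_\alpha).
\]

Shrink $C_0$ so that the cohomology sheaves of $\mathcal M_1$, and those of $\mathcal M_2$ on the diagonal, are lisse. Let $\C_1$ and $\C_2$ be their associated graded sheaves for the weight filtration. These are geometrically semisimple by \cite[3.4.1]{D2}. They are graded by cohomological degree and by charge, and $|\kappa_j|\le re$ on $\C_r$. We write $\C_r^0$ for the part of cohomological degree $0$. Tensor factors are permuted with the sign rule for both the cohomological and the exterior degree.

For $C\subset C_0$ open and dense, let $C^{[m]}\subset C^m$ be the set where no three coordinates coincide. For $M\subset(\PP^1)^n$, let $\Omega(M,C)\subset M\times C^{[m-n]}$ be the set where the two groups of coordinates have no value in common.

\begin{lemma}\label{structure}
There is a graded morphism $\rho:\C_2\to\C_1\otimes\C_1$, injective in degree $0$, with the following property. Let $\F_m$ be the graded sheaf on $C_0^{[m]}$ whose stalks have a tensor factor $\C_1$ for each simple coordinate and $\C_2$ for each double one, with cospecialization maps given by $\rho$. Let $i_M:M\to(\PP^1)^n$ be a smooth locally closed subvariety on which $\mathcal P=\mathscr H^*(i_M^!\mathcal K_n)$ is lisse. Then the cohomology sheaves of the $!$-restriction of $\mathcal K_m$ to $\Omega(M,C_0)$ have an $\Sg_{m-n}$-stable filtration with associated graded $\mathcal P\boxtimes\F_{m-n}$.
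\end{lemma}
\begin{proof}
At a point of $\Omega((\PP^1)^n,C_0)$, apply Lemma \ref{split}(2) with $I$ the set of values of the last $m-n$ coordinates. Near any one zero of $D=f^eD_0$, the other roots of $f$ multiply $w$ by a unit and $D$ by the fourth power of that unit. Multiplication by a unit is an automorphism of $\J_z$ that fixes $W_z$, and a fourth power has a preferred square root. Lemma \ref{jets} and the K\"unneth formula thus give, on the strict localization,
\begin{equation}\label{product}
\mathcal K_m\simeq\mathcal K_n\boxtimes\mathcal M_{r_1}\boxtimes\mathcal M_{r_2}\boxtimes\cdots,
\end{equation}
where $r_1,r_2,\ldots\in\{1,2\}$ are the multiplicities of the points of $I$. The same holds after $!$-restriction in the first factor.

Filter the cohomology of the stalk by the total weight of the factors $\mathcal M_r$. The isomorphism \eqref{product} depends on the choice in \eqref{dec}. An endomorphism $r\wedge\xi$ acts on the exterior algebra as a sum of two products, each involving wedge or contraction with $r$. As $R$ has weight $-1$, it strictly lowers our filtration. So the filtration and the isomorphism on graded pieces are independent of choices. They therefore glue along each stratum.

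The same argument applies to $\mathcal M_2$ near the diagonal. Off the diagonal, its cohomology is filtered with associated graded $\C_1\boxtimes\C_1$, whose pieces are pure and extend to lisse sheaves across the diagonal. Cospecialization from a closed point of the diagonal commutes with Frobenius, so it is strict for the filtrations. On graded pieces it defines $\rho$. In degree $0$ it is an inclusion of spaces of invariants, so $\rho$ is injective there. Finally, a decomposition \eqref{dec} at a double point, followed by a splitting of $\BB_{W_1W_2}$, is a decomposition \eqref{dec} at nearby points. Hence \eqref{product} identifies all cospecialization maps with tensor products of $\rho$.
\end{proof}

We shall twice use the following observation, which comes from Poincar\'e duality and proper base change for $\Omega(M,C)\to M$.
\begin{enumerate}
\item[$(*)$] Let $M$ be smooth, and let $\mathcal P$ be a complex on $M$ with lisse cohomology in degrees at least $\gamma$. Every charge in $H^i(\Omega(M,C),\mathcal P\boxtimes\F_{m-n})^{\Sg_{m-n}}$ is the sum of a charge of $\mathcal P$ and a charge in $H^{i'}(C'^{[m-n]},\F_{m-n})^{\Sg_{m-n}}$, for some $i'\le i-\gamma$ and some dense open $C'\subset C$.
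\end{enumerate}

\subsection{The terms of degree zero}
We recall skew Howe duality \cite{Howe}. Let $V$ have dimension $2k$ and let $\BB$ be symplectic. The Lie algebra
\[
\mathfrak s=\mathfrak{sp}(V\oplus V^\vee)=\Sym^2V\oplus\mathrm{End}(V)\oplus\Sym^2V^\vee
\]
acts on $\bigwedge(V\otimes\BB)$, commuting with $\mathrm{Sp}(\BB)$, and orthogonal sums of spaces $\BB$ give tensor products of $\mathfrak s$-modules. The $\mathrm{Sp}(\BB)$-invariants form the irreducible module of highest weight $\frac12(\dim\BB,\dots,\dim\BB)$.

Taking $V=\V'$ gives a sheaf $\mathfrak s$ of Lie algebras, pure of weight $0$. It acts on $\C_1$ and $\C_2$, and $\rho$ is equivariant. The projector $Q_j$ onto $\V'_j$ acts by the charge $\kappa_j$.

\begin{lemma}\label{monodromy}
For $r=1,2$, every highest weight of $\mathfrak s$ on $\C_r^0$ is $\frac12(re,\dots,re)+O_k(1)$.
\end{lemma}
\begin{proof}
As an $\mathfrak s$-module, the stalk at $z$ is the space of invariants in $\bigwedge(\V'_z\otimes\BB)$ of the local monodromy group $\Gamma\subset\mathrm{Sp}(\BB)$ of $\J_z$. Near $z$, the form $F$ is a product of four pairwise independent linear forms. Correspondingly $W=W_1W_2W_3W_4$, with each factor of degree $re/4$, and the map from $\J_z$ to the coefficients of any two factors is smooth.

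The space $H^1_c(\mathbb A^1,\chi_W)\subset\BB$ has a natural $\mathbb Z_2$-lattice. Its reduction modulo $2$ is the space of even sets of roots of $W$, paired by the parity of their intersection. We exhibit two kinds of transvection in $\Gamma$.

At a generic point of the discriminant of $W_i$, exactly two roots meet. The Picard--Lefschetz formula gives a transvection whose vector reduces to this pair of roots. The corresponding transpositions generate the Galois group of $W_i$, which is transitive. So these pairs form a connected graph on the roots of $W_i$.

At a generic point of the resultant of $W_1$ and $W_2$, the pair $w$ has a simple zero, and one root of each $W_i$ lies there. Along a transversal curve these four roots move with distinct velocities, because the linear forms are pairwise independent. After one blow-up the double cover degenerates to a curve with two nodes, exchanged by the involution. This gives a transvection whose vector reduces to the set of these four roots.

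Join two of these vectors when their pairing is non-zero. Reduction modulo $2$ shows that the resulting graph is connected, and that the span $\BB_0$ of the vectors has dimension at least $re-4$. The transvections therefore act irreducibly on the quotient of $\BB_0$ by its radical, which has dimension at least $re-8$. By \cite[5.11]{D1}, an irreducible group generated by symplectic transvections is Zariski dense in the symplectic group.

Taking a Levi subgroup, we find an orthogonal decomposition $\BB=\BB'\oplus\BB''$ with $\dim\BB''\le8$ such that $\mathrm{Sp}(\BB')$ lies in the Zariski closure of $\Gamma$. The invariants of $\Gamma$ lie in $\bigwedge(\V'_z\otimes\BB')^{\mathrm{Sp}(\BB')}\otimes\bigwedge(\V'_z\otimes\BB'')$, and the lemma follows from Howe duality.
\end{proof}

Let $L$ be the part of $H^0(C_0,\C_1^0)$ of even exterior degree, viewed inside one stalk. Let $L_m\subset L^{\otimes m}$ be the space of symmetric tensors that lie in $\rho(\C_2^0)$ in every pair of factors.

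\begin{lemma}\label{casimir}
There is $A_1$, depending only on $k$, such that every charge of $L_m$ satisfies $|\kappa_j|\ge(e-A_1)m-ke$ for all $j$.
\end{lemma}
\begin{proof}
Normalize the invariant form on $\mathfrak s$ so that the standard weights are orthonormal. By Lemma \ref{monodromy}, the Casimir operator has eigenvalues $kr^2e^2/2+O_k(e)$ on $\C_r^0$. Let $\Theta\in\mathfrak s\otimes\mathfrak s$ be the Casimir tensor. On $\C_1^0\otimes\C_1^0$, the operator $2\Theta$ is the total Casimir operator minus those of the two factors.

The $\V'_j$ are irreducible, symplectic and pairwise non-isomorphic. So the $\pi_1(C_0)$-invariants of $\mathfrak s$ are spanned by the $Q_j$, and
\[
\Theta=\tfrac12\sum_jQ_j\otimes Q_j+\Theta',\qquad\Theta'\in\mathfrak p\otimes\mathfrak p,
\]
where $\mathfrak p$ is the sum of the non-trivial constituents of $\mathfrak s$.

Monodromy acts semisimply on $\V'\oplus\C_1^0$, normalizes $\mathfrak s$, and commutes with the $Q_j$. Together with $\mathrm{Sp}_{4k}$, its Zariski closure generates a reductive group. Choose a maximal compact subgroup containing compact forms of the monodromy group and of the charge torus, and give the stalk of $\C_1^0$ an invariant Hermitian product. The Casimir operators and the $Q_j$ are then self-adjoint. Moreover $\mathfrak pL$ is orthogonal to $L$, since it has no trivial constituent.

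Let $\psi\in L_m$ be a unit vector of charge $\kappa$. For two distinct factors $\alpha,\beta$ it follows that
\[
\sum_j\big\langle Q_j^{(\alpha)}Q_j^{(\beta)}\psi,\psi\big\rangle=\big\langle2\Theta^{(\alpha\beta)}\psi,\psi\big\rangle=2ke^2-ke^2+O_k(e).
\]
The terms with $\alpha=\beta$ are non-negative, so $\sum_j\kappa_j^2\ge m(m-1)(ke^2-A_1e)$. Since every $|\kappa_j|$ is at most $em$, we get $e^2m^2-\kappa_j^2\le ke^2m+A_1em^2$. Dividing by $em+|\kappa_j|$ proves the lemma.
\end{proof}

\subsection{The cohomology of $\F_m$}

\begin{lemma}\label{config}
There is $A_2$, independent of $m$, $i$ and the dense open set $C\subset C_0$, such that every charge in $H^i(C^{[m]},\F_m)^{\Sg_m}$ satisfies
\begin{equation}\label{bound}
|\kappa_j|\ge(e-A_1)m-6ei-A_2\qquad(1\le j\le k).
\end{equation}
\end{lemma}
\begin{proof}
By semisimplicity $\C_2\simeq\ker\rho\oplus\operatorname{im}\rho$. Put $\mathcal D=\ker\rho\oplus(\operatorname{coker}\rho)[-1]$, which lies in degrees at least $1$. We define a complex $\T_m$ on all of $C^m$. It has one summand for each collection of disjoint pairs of indices. That summand is supported where the coordinates in each pair agree, and it is the external product of $\mathcal D$ for each pair and $\C_1$ for each unpaired index. The differential restricts two unpaired factors to their diagonal and projects to $\operatorname{coker}\rho$. Locally on $C^{[m]}$ this is a product of the cases $m=1,2$, so it is quasi-isomorphic to $\F_m$ there.

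We first bound the charges in $H^i(C^m,\T_m)^{\Sg_m}$. Filter by the number of factors $\operatorname{coker}\rho$, take the first page of the spectral sequence, dualize, and sum over $m$. By the K\"unneth formula the result is a free graded-commutative algebra. Its generators are $H^*(C,\C_1)^\vee$, of size $1$, and $(H^*(C,\mathcal D)^{\Sg_2})^\vee$, of size $2$, where size means the grading by $m$. The differential is a derivation sending generators of size $2$ to quadratic expressions in those of size $1$.

Single out the generators $L^\vee$ and $P$, where $P$ is the part of even exterior degree in the dual of $H^0(C,(\operatorname{coker}\rho)^0)^{\Sg_2}$. Neither depends on $C$. Give them weight $0$, and give the other generators weight $1$ in size $1$ and weight $-1$ in size $2$. The differential does not decrease this weight, and its weight-preserving part is the Koszul differential of $P\to\Sym^2L^\vee$. The homology of this Koszul complex is a finitely generated module over
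\[
\Sym(L^\vee)/(P)=\bigoplus_mL_m^\vee .
\]

Among the other generators, those of degree $0$ are odd and finite in number, independently of $C$. The rest have degree at least $1$ and size at most $2$. So a charge in degree $i$ and size $m$ differs from a charge of some $L_{m'}$ by at most $e(m-m')$ in each coordinate, where $0\le m-m'\le2i+O(1)$. By Lemma \ref{casimir}, the bound \eqref{bound} holds for $H^i(C^m,\T_m)^{\Sg_m}$, even with $4ei$ in place of $6ei$. This fixes $A_2$.

We pass to $C^{[m]}$ by induction on $i$, for all $m$ and $C$ at once. It remains to consider $H^{i+1}$ of $\T_m$ with supports in $C^m\setminus C^{[m]}$. Stratify this set by the blocks of three or more equal coordinates. Up to permutation a stratum is $\Omega(M,C)$, where $M\subset C^n$ is smooth of codimension $\gamma\ge2n/3$ and $n\ge3$.

Near such a stratum $\T_m=\T_n\boxtimes\T_{m-n}$. Each summand of $\T_n$ is lisse on a diagonal, and lies in degrees at least the codimension of that diagonal. So $i_M^!\T_n$ has lisse cohomology in degrees at least $\gamma$, with charges at most $en$ in absolute value. By $(*)$ we are reduced to degrees $i'\le i+1-\gamma\le i-n/3$. The inductive hypothesis gives
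\[
|\kappa_j|\ge(e-A_1)(m-n)-6e(i-n/3)-A_2-en,
\]
which implies \eqref{bound}.
\end{proof}

\subsection{Conclusion of the proof}
Call a coordinate of a point of $(\PP^1)^m$ \emph{exceptional} if it lies outside $C_0$ or equals at least two other coordinates. The locus with at least $n$ exceptional coordinates is closed, of codimension at least $2n/3$. Since $\mathcal K_m$ is deep, we may compute \eqref{goal} on the open set with at most $2i+3$ exceptional coordinates.

This open set is stratified by permutations of sets $\Omega(M,C_0)$, with $M\subset(\PP^1)^n$ as in Lemma \ref{structure} and $n\le2i+3$. The charges of $i_M^!\mathcal K_n$ are at most $en+O(1)$ in absolute value. Filtering by supports and using Lemma \ref{structure}, $(*)$ and Lemma \ref{config}, we find that every charge in \eqref{goal} satisfies
\[
|\kappa_j|\ge(e-A_1)m-2en-6ei-O(1)\ge\Big(4-\frac{4A_1}e\Big)h-10ei-O(1).
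\]
We may assume $\eta<1$. Choosing $e\ge12A_1/\eta$ and $\delta_1=\eta/(30e)$ proves Proposition \ref{main}. Only the $O(1)$ term depends on the curves. \qed

\section{Upper bounds for Betti numbers}\label{betti}

We use the following theorem of Wan and Zhang \cite[\S1.1]{WZ}. If $V\subset\mathbb A^n$ is cut out by any number of equations of degree at most $g$, then
\begin{equation}\label{WZ}
\sum_i\dim H^i_c(V)\le3(24g+12)^n.
\end{equation}

\begin{proposition}\label{bettiprop}
We have $\sum_i\dim H^i(U,\W)\le A^h$.
\end{proposition}
\begin{proof}
By duality we may use compact supports, and we may fix the exterior degrees $l_j\le N_j$. Put $\mathcal G=\V_j\otimes\chi_D$ and $l=l_j$. By \cite[XVII, 5.5.21]{SGA4}, a shift of $\bigwedge^lH_j$ is the direct image along $\Sym^l\PP^1$ of the sheaf with stalk $\bigotimes_z\Sym^{n_z}\mathcal G_z$ at $\sum n_zz$.

Stratify by the multiplicities at $S$. Write the rest of the divisor as $g_1g_2\cdots$, where the $g_i$ are monic, $g_1$ is square-free and prime to $S$, and $g_{i+1}\mid g_i$. Stratify also by the degrees of the $g_i$. This gives $2^lh^{O(1)}$ strata. On each of them the points of $S$ contribute $h^{O(1)}$ rank one summands of $\mathcal N$. The other points contribute a direct summand of $\bigotimes_i\bigotimes_{g_i(z)=0}\mathcal G_z$.

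Outside $S$, the complex $\mathcal G[-2]$ is geometrically a direct summand of the compactly supported cohomology of the fibres of
\[
y^2=x^3+a_jD^2x+b_jD^3,\qquad \xi\xi'=1 .
\]
The factor $\Gm$ puts $\mathcal G$ in even degree, so no sign character appears when roots are permuted. It is therefore enough to bound the Betti numbers of the variety that parametrizes a point of $U$, square roots of $D$ along $S$, and for each $j$ the polynomials $g_i$ with a solution of these equations modulo each $g_i$.

This variety is defined by equations of bounded degree in $O_k(h)$ variables. Square-freeness of $D$ and of $g_1$ is expressed by B\'ezout identities with the derivative, whose coefficients are unique under the usual degree bounds. Divisibilities and congruences are expressed by introducing the quotients. We reduce $a_jD^2$ and $b_jD^3$ modulo $g_1$, then reduce the remainders modulo $g_2$, and so on, which takes $O(h+\sum\deg g_i)$ variables in all. Now apply \eqref{WZ}.
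\end{proof}

\section{Proof of Theorem \ref{moment}}

We begin with the Euler product. Let $\lambda(P)$ and $\V_E$ be the normalized traces and the sheaf of $E$. For $P\notin S$ we have
\[
\sum_{u,v\bmod P}\Big(\frac{F(u,v)}P\Big)=-(|P|-1)|P|^{1/2}\lambda(P),
\]
and the classes modulo $P^2$ with $P^2\mid F(u,v)$ have density at most $5|P|^{-2}$. In the definition of $\mathcal A_P$, the mean of $\chi$ is thus $-\lambda(P)|P|^{-1/2}+O(|P|^{-3/2})$, and that of $\chi^2$ is $1+O(|P|^{-1})$. For $|T_j|\le q^{1/8}$, writing $t_j=T_j^{\deg P}$, we get
\[
\mathcal A_P=1+\frac1{|P|}\Big(\sum_j\lambda_j(P^2)t_j^2+\sum_{i<j}\lambda_i(P)\lambda_j(P)t_it_j-\sum_j\lambda(P)\lambda_j(P)t_j\Big)+O_k(|P|^{-3/2}).
\]
For a sheaf $\mathcal U$, put $L^S(\mathcal U,x)=\prod_{P\notin S}\det(1-x^{\deg P}\mathrm{Frob}_P\,|\,\mathcal U)^{-1}$. Then
\[
\mathcal A(T)=\mathcal B(T)\,\frac{\prod_jL^S(\Sym^2\V_j,T_j^2/q)\prod_{i<j}L^S(\V_i\otimes\V_j,T_iT_j/q)}{\prod_jL^S(\V_E\otimes\V_j,T_j/q)},
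\]
where $\mathcal B$ is an Euler product that converges absolutely for $|T_j|\le q^{1/8}$. None of its factors vanishes at $(1,\dots,1)$.

By \cite{D2}, these $L$--functions have no zeros in $|x|<q^{-1/2}$. Those in the numerator have no poles, since their sheaves have no geometric invariants. By the isogeny theorem, $L^S(\V_E\otimes\V_j,x)$ has a pole of order exactly $\nu_j$ at $x=1/q$. This proves the assertions about $\mathcal A$. It also shows that the Taylor coefficients of $\mathcal A$ satisfy $\alpha(l)\ll q^{-|l|/8}$, where $l=(l_1,\dots,l_k)$ and $|l|=\sum l_j$.

Let $M(l)$ be the coefficient of $\prod T_j^{l_j}$ in $q^{-\dim Z}\sum_{\mathcal H_h}\prod_j\LL(E_j\otimes\chi_D,T_j)$.

\begin{lemma}\label{short}
For $q$ large there is $\sigma>0$, independent of $h$, such that
\[
M(l)=\sigma\alpha(l)+O\big(A^hq^{-h/66}\big)\qquad\text{for }|l|\le h/33.
\]
\end{lemma}
\begin{proof}
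Expand the $L$--functions as sums over effective divisors $f_j$ of degree $l_j$. The coefficients $\prod_j\lambda_j(f_j)|f_j|^{-1/2}$ have total absolute value $O(A^hq^{|l|/2})$. So it is enough to average $\chi_D(f_1\cdots f_k)$ with an error $O(A^hq^{-h/33})$.

Impose the conditions at $S$, which say that $D$ reduces to a non-zero square at each place. They have positive density, as one sees by taking $v=1$ in the residue field and using Hasse's bound. Detect square-freeness by $\sum_{g^2\mid D}\mu(g)$, with $g$ monic and prime to $S$.

For $\deg g\le h/8$, all conditions depend on $(u,v)$ modulo a divisor of degree at most $h$. The average is then exactly a product of local means. Completing the sum of these main terms over all $g$ costs $\sum_{\deg g>h/8}5^{\omega(g)}|g|^{-2}\ll A^hq^{-h/8}$. The completed sum produces $\sigma\alpha(l)$, where $\sigma$ is the convergent product of the local densities.

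The terms with $\deg g>h/8$ are bounded by counting the solutions of $F(u,v)=g^2D_1$ with $\deg F(u,v)=2d$. For each degree of $g$, these form a variety that is quasi-finite over $Z_{\lceil h/4\rceil}$. By Lemma \ref{codim} it has dimension at most $\dim Z-h/33$. It is defined by equations of bounded degree in $O(h)$ variables. By \eqref{WZ} and Deligne's bound, it has $O(A^hq^{\dim Z-h/33})$ points over $\Fq$.
\end{proof}

The trace of Frobenius on $\mathcal N$ is $2^{\#S}$ on $\mathcal H_h$ and is zero on the rest of $U(\Fq)$. The trace formula and Poincar\'e duality give
\[
M(l)=\pm2^{-\#S}\sum_i(-1)^i\operatorname{Tr}\Big(\mathrm{Frob}^{-1}\,\Big|\,H^i\big(U,\textstyle\bigotimes_j\bigwedge^{l_j}H_j\otimes\mathcal N\big)\Big).
\]
By \cite{D2}, the eigenvalues of Frobenius on $H^i$ have absolute value at least $q^{i/2}$. Apply Proposition \ref{main} with $\eta=1/(40k)$, and recall that $N_j=8h+O(1)$. Together with Proposition \ref{bettiprop}, this gives
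\[
M(l)\ll A^hq^{-\delta_1h/2}\qquad\text{unless}\qquad\sum_j\min(l_j,N_j-l_j)\le h/33.
\]

The remaining coefficients are given by Lemma \ref{short} and the functional equations \eqref{fe}. Sum over $l$ with $1/2\le|T_j|\le2$, and complete the $2^k$ resulting series using $\alpha(l)\ll q^{-|l|/8}$. Then divide by $M(0)=q^{-\dim Z}|\mathcal H_h|$. We obtain the formula of the theorem with an error $O(A^hq^{-2\delta h})$ for some $\delta=\delta(k)>0$. It remains to take $q_0(k)\ge A^{1/\delta}$. \qed

\section{Proof of Theorem \ref{pattern}}

\begin{lemma}\label{nonvanishing}
Let $q\ge q_0(k)$, and let $r_j\in\{\nu_j,\nu_j+1\}$ satisfy $(-1)^{r_j}=\epsilon_j$. Then there are $\gg_\varepsilon X^{1/2-\varepsilon}$ square-free $D$ with $|D|\le X$ such that $E\otimes\chi_D$ has positive rank, and such that for each $j$ the analytic rank $r_{E_j\otimes\chi_D}$ is at most $r_j$ and has the same parity.
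\end{lemma}
\begin{proof}
Put $\Lambda_j(D,z)=\exp(-N_jz/2)\,\LL(E_j\otimes\chi_D,\exp z)$. By \eqref{fe}, this function of $z$ has the parity of $r_j$. Apply Cauchy's formula to Theorem \ref{moment} on the circles $|z_j|=1/h$. All $2^k$ main terms contribute equally to the coefficient of $\prod z_j^{r_j}$. The mean of this coefficient in $\prod_j\Lambda_j(D,z_j)$ is therefore
\[
2^k\beta\prod_j(-N_j/2)^{r_j-\nu_j}\big(1+O(1/h)\big),
\]
where $\beta\ne0$ is the coefficient of $\prod z_j^{\nu_j}$ in $\mathcal A(\exp z_1,\dots,\exp z_k)$.

The Lindel\"of bound, which follows from the Riemann hypothesis (see \cite{AT} or \cite[\S4]{BFKR}), gives $\Lambda_j^{(r_j)}(D,0)\ll_\varepsilon q^{\varepsilon h}$. Since $|\mathcal H_h|\asymp q^{2h}$, these $k$ derivatives are all non-zero for $\gg_\varepsilon q^{(2-\varepsilon)h}$ pairs $(u,v)$. A given $D$ arises from $O_\varepsilon(q^{\varepsilon h})$ pairs, because $v\mid D$ and $u$ is then a root of a cubic. Taking $h$ maximal with $q^{4h+6c}\le X$ gives the stated count.

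Finally we show that the point $(u/v,1/v^2)$ has infinite order for large $h$. It is not $2$-torsion. A torsion point of $E\otimes\chi_D$ that is not $2$-torsion has a multiple of order $4$ or of odd prime order. This multiple gives a torsion point of $E$ whose field of definition is $K(\sqrt D)$. If its order is prime to $q$, that field is unramified outside $S$, which is false for large $h$. There are only finitely many points whose order is the characteristic, and they account for finitely many $D$.
\end{proof}

To prove the theorem, replace the $E_j$ by a common twist so that $\epsilon_j=(-1)^{r_j}$. This changes $X$ only by a constant factor. Take $E=E_1$, so that $\nu_1=1$ and $\nu_j=0$ for $j\ge2$. For the $D$ of Lemma \ref{nonvanishing} we have $r_{E_j\otimes\chi_D}=r_j$ when $j\ge2$, and $r_{E_1\otimes\chi_D}\in\{0,2\}$. The Mordell--Weil rank is at most the analytic rank \cite{Tate}, so the value $0$ is excluded. \qed

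\section{Proof of Theorem \ref{determine}}

The $j$-invariant of $E_1$ has a pole, so some quadratic twist of $E_1$ has multiplicative reduction at a place. Twisting further by an element that is a non-square unit there, and a square at the other bad places, changes the root number. After twisting $E$ and $E_1$ by the same character, we may therefore assume that $\epsilon_1=1$.

Now apply Lemma \ref{nonvanishing} with $k=1$ and $\nu_1=r_1=0$. For the resulting $D$, Tate's inequality shows that both ranks of $E_1\otimes\chi_D$ are zero and that both ranks of $E\otimes\chi_D$ are positive. \qed

\section{Proof of Corollary \ref{allq}}

Fix an odd $n$ with $5^n\ge q_0(1)$, and put $B=2n$. Suppose that $E_1$ is non-isotrivial and has the same rank as $E$ over every extension of degree at most $B$. The rank over a quadratic extension is the sum of the ranks of the curve and its twist. Hence all quadratic twists of the two curves over $K'=\mathbb F_{q^n}(t)$ have equal ranks.

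By Theorem \ref{determine} the curves are isogenous over $K'$. As $E_1$ is non-isotrivial, $\mathrm{Hom}_{K'}(E,E_1)$ is infinite cyclic. The group $\mathrm{Gal}(K'/K)$ has odd order and so acts trivially on it. The curves are therefore isogenous over $K$. \qed

\end{document}
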